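\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\sm}{\mathfrak m}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\hs}{\mathrm{HS}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
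\title{Cutoff for the stochastic Ising model near criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubetzky and Sly proved that Glauber dynamics for the Ising model on $(\Z/n\Z)^d$ has cutoff with a bounded window at every fixed $\beta<\beta_c$. We let the temperature approach the critical point as the volume grows.

For $d\ge7$ and $\delta=\beta_c-\beta\ge n^{-c}$, where $c=c(d)>0$, we prove cutoff with a window of order exactly $1/\delta$. It occurs when the total magnetization reaches the order $\sqrt{n^d/\delta}$ of its equilibrium fluctuations. When $\delta$ is polynomially small, this time differs at leading order from the cutoff location at fixed temperature. In every dimension we give a quantitative criterion for cutoff with a window of the order of the relaxation time, which also allows $\beta\to\beta_c$.
\end{abstract}
\maketitle

\section{Introduction}

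Glauber dynamics for the Ising model slows down as the inverse-temperature $\beta$ increases to its critical value $\beta_c$. On the torus $\Lambda=(\Z/n\Z)^d$, with $N=n^d$ sites, Lubetzky and Sly~\cite{LS16} showed that at each fixed $\beta<\beta_c$ it has \emph{cutoff}: the distance to equilibrium falls from near $1$ to near $0$ within $O(1)$ of the time
\[ t_\sm=\inf\{t:\sm_t\le N^{-1/2}\}\,,\]
where $\sm_t$ is the expected spin at time $t$ from the all-plus state. Their constants depend on $\beta$ in an unspecified way. We address two questions about the regime where $\delta=\beta_c-\beta$ tends to $0$ with $n$.

\smallskip
(i) \emph{Fixed vs.\ near-critical temperature:} does cutoff survive critical slowing down? On the complete graph with $N$ vertices, Ding, Lubetzky and Peres~\cite{DLP} proved cutoff with window $1/\delta$ whenever $\delta^2N\to\infty$, and no cutoff when $\delta^2N$ is bounded. One expects the same on tori of dimension $d\ge5$.

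Earlier work on tori: the cutoff theorems that we know of keep $\beta$ fixed. The full range $\beta<\beta_c$ is covered by~\cite{LS16}, and also by~\cite{LS13} combined with~\cite{DSS}. The extensions to other graphs and models in~\cite{LS17,PS,SY} are for sufficiently high temperatures.

\smallskip
(ii) \emph{Width and center of the window:} how do these depend on $\delta$? The window should be of the order of the relaxation time.

Earlier work on tori: for $d\ge5$, Bauerschmidt and Dagallier~\cite{BD} bounded the relaxation and log-Sobolev times by a power of $1/\delta$. We know of no published bound on the window that is explicit in $\delta$.

\subsection{Results}
Our main result answers both questions in high dimensions, up to a polynomially small distance from $\beta_c$. Set
\begin{equation}\label{eq:tdelta}
t_\delta=\inf\big\{t:\sm_t\le(\delta N)^{-1/2}\big\}\,.
\end{equation}

\begin{maintheorem}\label{thm:main}
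Let $d\ge7$. There are $c,C>0$, depending only on $d$, such that the following holds for continuous-time heat-bath dynamics on $(\Z/n\Z)^d$ at any sequence $\beta=\beta_n$ with $0\le\beta\le\beta_c-n^{-c}$. For any fixed $0<\epsilon\le\frac14$ and large $n$, we have $c\log n\le\delta\,t_\delta\le C\log n$ and
\begin{align*}
\tmix(1-\epsilon)&\ge t_\delta-C\delta^{-1}\log(1/\epsilon)\,,\\
\tmix(\epsilon)&\le t_\delta+C\delta^{-1}\log(1/\epsilon)\,,\\
\tmix(\epsilon)-\tmix(1-\epsilon)&\ge c\,\delta^{-1}\log(1/\epsilon)\,.
\end{align*}
In particular, there is cutoff at $t_\delta$, and its window has order exactly $1/\delta$. The same bounds hold for the mixing times from the all-plus state.
\end{maintheorem}

For $d\ge7$ this strengthens \cite[Theorem 1]{LS16} in three ways.
\begin{enumerate}[(a)]
\item The range of temperatures extends from fixed $\beta<\beta_c$ to $\beta\le\beta_c-n^{-c}$.
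\item The constant $C_{\beta,d}$ of that theorem becomes $C_d/(\beta_c-\beta)$, which is the optimal order.
\item The center is corrected. The proof gives $t_\sm-t_\delta\asymp\delta^{-1}\log(1/\delta)$ for small $\delta$. This is $O(1)$ at fixed $\beta$, but it is a positive fraction of the mixing time when $\delta$ is a power of $n$.
\end{enumerate}

The existence of the cutoff follows from a criterion valid in all dimensions. Let $\lambda$ be the spectral gap, $\tau$ the log-Sobolev time (see \S\ref{sec:prelim}), and $d_\tv(t)$ the worst-case distance to equilibrium.

\begin{maintheorem}\label{thm:crit}
Let $d\ge2$. There are $c,C>0$, depending only on $d$, such that the following holds for any sequence $\beta_n\in[0,\beta_c)$ with
\begin{equation}\label{eq:eta}
\eta:=(\lambda\tau)^2\,\frac{\log(\tau\log n)}{\log n}\le c\,.
\end{equation}
There is a time $t_\star$ with $|2\lambda t_\star-\log N|\le C\eta\log N$ such that, for each fixed $s\in\R$,
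\[ d_\tv(t_\star+s/\lambda)=\erf\big(e^{-\theta s}/\sqrt8\,\big)+o(1)\qquad\text{for some }\theta=\theta_n(s)\in[1,1+C\eta]\,.\]
In particular, there is cutoff with a window of order exactly $1/\lambda$.
\end{maintheorem}

Let $\chi_\beta$ be the susceptibility of the torus. The bound $\tau\le C\exp(C\int_0^\beta\chi_b\,db)$ of~\cite{BD} verifies~\eqref{eq:eta} whenever $\int_0^\beta\chi_b\,db\le c'\log\log n$ for a small $c'=c'(d)>0$. So in every dimension the conclusion holds for $\beta_n$ tending slowly enough to $\beta_c$. For $d=5,6$ it holds whenever $\delta\ge(\log n)^{-c''}$. To reach polynomially small $\delta$ we need $\lambda\tau$ to be bounded, and a bound on $\tau$ by an unspecified power of $1/\delta$ does not give this. We therefore prove the following ingredient.

\begin{maintheorem}\label{thm:lsi}
Let $d\ge7$, let $n$ be large and let $0\le\beta\le\beta_c-1/n$. For every external field $h\in\R^\Lambda$ and every $f>0$, the Ising measure $\pi_{\beta,h}$ satisfies
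\[ \Ent(f)\le C\delta^{-1}\sum_{v}\pi_{\beta,h}(\Ent_vf)\,,\qquad C=C(d)\,.\]
At zero field, $\tau\asymp1/\lambda\asymp\chi_\beta\asymp1/\delta$.
\end{maintheorem}

\begin{remark*}
Theorem~\ref{thm:main} falls short of the expected statement, namely that for $d\ge5$ and $\beta_n<\beta_c$ there is cutoff if and only if $\delta n^{d/2}\to\infty$. Our exponent $c$ is small, because we need boxes much larger than the correlation length to be close to equilibrium well before the whole torus is. The condition $d\ge7$ comes from the cubic vertices in Lemma~\ref{l:tree}.
\end{remark*}

\subsection{Methods: pinned boxes and Gaussian observations}

\subsubsection*{Pinned boxes}
We split the torus into boxes separated by thin corridors, and replace the initial state in the corridors by an equilibrium sample. The update supports of~\cite{LS13} show that this changes nothing near the mixing time. The boxes then behave independently, and the distance to equilibrium becomes a function of a sum $V(t)$ of squared $L^2$-distances. The function $V$ decays at a rate of order $\lambda$, so polynomial losses in the other estimates do not widen the window.

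\subsubsection*{Gaussian observations}
For Theorem~\ref{thm:lsi} we follow~\cite{BD} and observe the spins through Gaussian noise; this is a stochastic localization~\cite{Eldan,CE}. The inequality of Ding, Song and Sun~\cite{DSS} bounds the conditional covariance at time $t$ by $D/t$, and the constant $D$ ends up in the exponent. A maximum principle shows that averaging over the noise reduces $D$ to $1+o(1)$. The error terms are tree diagrams in the style of~\cite{AN}, which we derive in arbitrary fields from Weitz's recursion~\cite{Weitz}.

\subsubsection*{Locating the cutoff}
To compare $V(t)$ with $\sm_t$, we show that a slowly relaxing monotone perturbation of equilibrium has a substantial projection on linear functions. The proof uses a log-Sobolev inequality for influences, in the spirit of~\cite{BKS}; a monotonicity of Rayleigh quotients, as in~\cite{KP}; and a directed Poincar\'e inequality, proved for the solid cube in~\cite{FP}.

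\subsection{Organization}
In \S\ref{sec:frame} we set up the framework and state three key lemmas. In \S\ref{sec:cutoff} we prove Theorems~\ref{thm:main} and~\ref{thm:crit} modulo these lemmas and Theorem~\ref{thm:lsi}. The first two lemmas are proved in \S\ref{sec:boxes}, Theorem~\ref{thm:lsi} in \S\ref{sec:lsi}, and the third lemma in \S\ref{sec:linear}.

\section{Framework of pinned boxes}\label{sec:frame}

\subsection{Preliminaries}\label{sec:prelim}
Throughout, $d\ge2$, $0\le\beta<\beta_c<\frac12$, and $n$ is large. The constants $c,C$, and those implicit in $\asymp$, depend only on $d$. For $S\subset\Lambda$, we write $S^r$ for the set of sites within graph distance $r$ of $S$.

\subsubsection*{Glauber dynamics and mixing}
The Ising measure on $\{\pm1\}^\Lambda$ is
\[ \pi_{\beta,h}(\sigma)\propto\exp\Big(\beta\sum_{uv}\sigma_u\sigma_v+h\cdot\sigma\Big)\,,\]
where the sum is over the edges, and $\pi=\pi_{\beta,0}$. Let $\Pi_v,\var_v,\Ent_v$ denote the expectation, variance and entropy conditional on all spins other than $\sigma_v$; here $\Ent f=\pi(f\log f)-\pi(f)\log\pi(f)$. The heat-bath dynamics $(X_t)$ has generator $\sum_v(\Pi_v-I)$, semigroup $P_t$ and Dirichlet form $\cE(f)=\sum_v\pi(\var_vf)$. Put
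\[ d_\tv(t)=\max_x\|\P_x(X_t\in\cdot)-\pi\|_\tv\,,\qquad\tmix(\epsilon)=\inf\{t:d_\tv(t)\le\epsilon\}\,.\]
We use the standard monotone coupling of all initial states. Under it, the all-plus and all-minus chains disagree at a given site at time $t$ with probability $\sm_t$, which is non-increasing in $t$.

Norms and inner products of functions of $\sigma$ refer to $\pi$. Let $\tau$ be the least constant such that $\Ent(f^2)\le\tau\cE(f)$ for all $f$. Let $G_{uv}=\pi(\sigma_u\sigma_v)$ and $\chi=\chi_\beta=\sum_vG_{0v}$. Then
\begin{equation}\label{eq:order}
1\le\chi\le1/\lambda\le\tau/2\,,\qquad\|P_tf\|_q\le\|f\|_p\quad\text{if }q-1\le e^{4t/\tau}(p-1)\,.
\end{equation}
The bound on $\chi$ uses the test function $\sum_v\sigma_v$. For the last two facts see~\cite{DS}.

\subsubsection*{A correlation inequality}
Consider a ferromagnetic Ising model on a finite graph. Let $h$ and $h'\ge0$ be fields, possibly infinite but not both at the same site. By \cite[Theorem 1.1]{DSS}, for every site $o$,
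\begin{equation}\label{eq:DSS}
\langle\sigma_o\rangle_{h+h'}-\langle\sigma_o\rangle_{h-h'}\le\langle\sigma_o\rangle_{h'}-\langle\sigma_o\rangle_{-h'}\,.
\end{equation}
Together with the FKG inequality, this gives $0\le\Cov_{\pi_{\beta,h}}(\sigma_u,\sigma_v)\le G_{uv}$ for all $h$.

\subsection{Update histories}
Set
\[ \kappa=\lambda\tau\ge2\,,\qquad t_1=40\lambda^{-1}\log N\,,\qquad R=\lceil20d\,t_1\rceil\,.\]
Until the end of \S\ref{sec:boxes} we assume~\eqref{eq:eta}. Since $\kappa^2\log R\le C\eta\log n$, taking $c$ small ensures that $R^{C\kappa^2}\le n^{1/100}$ for each of the finitely many constants $C$ that appear below.

A \emph{chain} is a sequence of updates at increasing times and at successively adjacent sites. Let $\cG$ be the event that no chain of $R$ updates occurs in $[0,t_1]$. Then
\[ \P(\cG^c)\le N(2dt_1)^R/R!\le Ne^{-R}\le N^{-100}\,.\]
On $\cG$, for $t\le t_1$, the spin $X_t(v)$ equals the one produced by running the dynamics in $\{v\}^R$ alone, with any boundary condition.

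For $U\subset\Lambda$ and a configuration $x$, let $\mu_t^{U,x}$ be the law at time $t$ of the dynamics started from $\pi(\cdot\mid\sigma_U=x_U)$. Let $f_t^{U,x}=P_tf_0^{U,x}$ be its density with respect to $\pi$.

\begin{lemma}\label{l:basic}
For $U\ne\emptyset$ and $t\ge\frac\tau4\log(3|U|)$,
\begin{equation}\label{eq:L4}
\|f_t^{U,x}-1\|_4\le(2|U|)^{C\kappa}e^{-\lambda t}\,.
\end{equation}
For $0\le t\le t_1$,
\begin{equation}\label{eq:mag}
R^{-d-1}e^{-\lambda t}\le\sm_t\le R^{C\kappa}e^{-\lambda t}+N^{-99}\,.
\end{equation}
\end{lemma}
\begin{proof}
Since $\pi(\sigma_U=x_U)\ge e^{-C|U|}$, we have $\|f_0^{U,x}\|_{1+1/|U|}\le C$. By~\eqref{eq:order}, the $L^2$-norm is at most $C$ at time $\frac\tau4\log|U|$. Now use the spectral gap, reserving a final time $\frac\tau4\log3$ to pass from $L^2$ to $L^4$. This gives~\eqref{eq:L4}.

With $U=\{v\}^R$, the expectation of $\sigma_v$ under $\mu_t^{U,+}$ is within $2\P(\cG^c)$ of $\sm_t$. So~\eqref{eq:L4} gives the upper bound in~\eqref{eq:mag}, which is trivial when $t<\frac\tau4\log(3|U|)$.

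For the lower bound, start two coupled chains from states that differ at one site. Their expected Hamming distance at time $t$ is at most $(2R+1)^d\sm_t+N^{-99}$. Applying this to the Lipschitz constant of an eigenfunction with eigenvalue $\lambda$ shows that this quantity is at least $e^{-\lambda t}\ge N^{-40}$.
\end{proof}

\subsection{Pinned boxes}
Let $\ell=\lceil R^{C_0\kappa}\rceil$, where $C_0=C_0(d)$ is a large constant fixed in \S\ref{sec:profile}. Partition $\Z/n\Z$ into arcs of lengths between $\ell$ and $2\ell$, and delete the first $6R$ points of each arc. Let $\cB$ be the collection of boxes that are products of $d$ of the shortened arcs. These boxes are at mutual distance more than $6R$, and they cover all but $6dRN/\ell$ sites. Define
\[ V_x(t)=\sum_{B\in\cB}\var(f_t^{B,x})\,,\qquad V(t)=\max_xV_x(t)\,.\]
Set $t_+=\lambda^{-1}\log N$, and define $t_-$ by $Ne^{-2\lambda t_-}=R^{5d}$. Note that $0.49\,t_+\le t_-\le\frac12t_+$.

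\begin{lemma}\label{l:bounds}
For $\frac14t_+\le t\le t_+$,
\[ R^{-2d-4}Ne^{-2\lambda t}\le cN\sm_t^2/\chi\le V_+(t)\le V(t)\le R^{C\kappa^2}Ne^{-2\lambda t}\,.\]
\end{lemma}

\begin{lemma}\label{l:profile}
Uniformly in $x$ and in $t\in[t_-,t_+]$,
\[ \|\P_x(X_t\in\cdot)-\pi\|_\tv=\erf\big(\sqrt{V_x(t)/8}\,\big)+o(1)\,.\]
\end{lemma}

The third lemma is a statement about $\pi$ alone, and does not assume~\eqref{eq:eta}.

\begin{lemma}\label{l:linear}
Let $d\ge7$ and $\delta\ge1/n$. For each $A\ge1$ there is $C_A=C_A(d)$ such that the following holds. If $\langle\rho,f\rangle\ge0$ for every increasing function $f$ (including the constants), then
\[ \|\rho\|_2^2\le\frac\chi A\,\cE(\rho)+\frac{C_A}\chi\sum_v\langle\rho,\sigma_v\rangle^2\,.\]
\end{lemma}

\section{Cutoff with an optimal window}\label{sec:cutoff}

\subsection{Proof of Theorem~\ref{thm:crit} modulo Lemmas~\ref{l:bounds} and~\ref{l:profile}}
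By the spectral theorem, $e^{2\lambda t}V_x(t)$ is a non-negative combination of non-increasing exponentials. Hence $\log V(t)+2\lambda t$ is convex and non-increasing. By Lemma~\ref{l:bounds}, its oscillation on $[\frac14t_+,t_+]$ is at most $C\kappa^2\log R\le C\eta\log N$. Convexity then bounds its slopes on $[\frac13t_+,t_+]$ in absolute value by $C\eta\lambda$. Thus, for $t\ne t'$ in this interval,
\begin{equation}\label{eq:slope}
V(t')=e^{-2\theta\lambda(t'-t)}V(t)\qquad\text{with}\quad1\le\theta\le1+C\eta\le2\,.
\end{equation}
The same argument applies to $V_+$.

Lemma~\ref{l:bounds} also gives $V(t_-)\to\infty$ and $V(t_+)\to0$. Define $t_\star\in(t_-,t_+)$ by $V(t_\star)=1$. The same lemma gives $|2\lambda t_\star-\log N|\le C\eta\log N$. By~\eqref{eq:slope}, for fixed $s$ and large $n$, the time $t_\star+s/\lambda$ lies in $[t_-,t_+]$, and $V$ equals $e^{-2\theta s}$ there. Lemma~\ref{l:profile} completes the proof. \qed

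\subsection{Proof of Theorem~\ref{thm:main} modulo Lemma~\ref{l:linear} and Theorem~\ref{thm:lsi}}
Theorem~\ref{thm:lsi} gives $\kappa\le C$ and $\lambda\asymp1/\chi\asymp\delta$. Hence~\eqref{eq:eta} holds when $\delta\ge n^{-c}$ and $c$ is small. We claim that
\begin{equation}\label{eq:Vm}
V(t)\asymp V_+(t)\asymp\delta N\sm_t^2\qquad\text{for }t\in[t_-,t_+]\,.
\end{equation}
The lower bounds are in Lemma~\ref{l:bounds}. For the upper bound, write
\[ f_t^{B,x}-1=(f_t^{B,+}-1)-(f_t^{B,+}-f_t^{B,x})\,.\]
By monotonicity, each of the two terms $\rho$ on the right satisfies the hypothesis of Lemma~\ref{l:linear}, and $0\le\langle\rho,\sigma_v\rangle\le2\sm_t$. By Lemma~\ref{l:local}(a) below, $\langle\rho,\sigma_v\rangle\le4N^{-30}$ when $v\notin B^{2R}$. The sets $B^{2R}$ are disjoint and $\sm_t\ge N^{-2}$, so the sum of $\langle\rho,\sigma_v\rangle^2$ over all $B$ and $v$ is at most $CN\sm_t^2$.

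Next, $\frac d{dt}\var(P_tf)=-2\cE(P_tf)$, and $\cE(P_tf)$ is non-increasing. Together with~\eqref{eq:slope}, this shows that for every $x$,
\[ \sum_B\cE(f_t^{B,x})\le\tfrac\lambda2V(t-1/\lambda)\le C\lambda V(t)\,.\]
Summing Lemma~\ref{l:linear} over the boxes, and using $\lambda\chi\le1$, we get
\[ V(t)\le\frac CA\,V(t)+C\,C_A\,\delta N\sm_t^2\,.\]
A large constant $A$ yields~\eqref{eq:Vm}.

By~\eqref{eq:Vm} and the monotonicity of $\sm_t$, we have $t_\delta\in(t_-,t_+)$ and $V(t_\delta)\asymp1$. In particular $t_\delta\asymp\delta^{-1}\log n$.

Let $v_\epsilon$ solve $\erf(\sqrt{v_\epsilon/8})=\epsilon$. By Lemma~\ref{l:profile}, $V(\tmix(\epsilon))\to v_\epsilon$ for each fixed $\epsilon\in(0,1)$. For $\epsilon\le\frac14$ we have
\[ v_\epsilon\asymp\epsilon^2\,,\qquad v_{1-\epsilon}\asymp\log(1/\epsilon)\,,\qquad\log(v_{1-\epsilon}/v_\epsilon)\asymp\log(1/\epsilon)\,.\]
The three inequalities of the theorem now follow from~\eqref{eq:slope}. For the all-plus state, use $V_+$ in place of $V$.

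Finally, $t_\delta\le t_\sm\le t_+$ by~\eqref{eq:mag}, so $V(t_\sm)\asymp\delta$. With~\eqref{eq:slope}, this gives the estimate on $t_\sm-t_\delta$ stated after the theorem. \qed

\section{Analysis of the pinned boxes}\label{sec:boxes}

\subsection{Bounds on $V$: Proof of Lemma~\ref{l:bounds}}
The last inequality follows from~\eqref{eq:L4}, since $|B|\le(2\ell)^d$. The first follows from~\eqref{eq:mag} and $\chi\le1/\lambda\le R$.

For the second, let $M_B=\sum_{v\in B}\sigma_v$, so that $\var M_B\le|B|\chi$. We have $\langle f_t^{B,+},\sigma_v\rangle\ge0$ for all $v$. If $\{v\}^R\subset B$, which holds for at least half of the sites of $B$, then this quantity is at least $\sm_t-2\P(\cG^c)\ge\frac12\sm_t$. Therefore
\[ \var(f_t^{B,+})\ge\langle f_t^{B,+},M_B\rangle^2/\var M_B\ge c|B|\sm_t^2/\chi\,,\]
and we sum over $B$. \qed

\subsection{Approximate independence}

\begin{lemma}\label{l:local}
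Let $t\le t_1$. The following hold up to an error $N^{-30}$ in total variation.
\begin{enumerate}[\rm(a)]
\item The marginal of $\mu_t^{U,x}$ on a set $S$ equals that of $\mu_t^{U\cap S^{2R},x}$.
\item If $S_1,S_2,\ldots$ are at mutual distance more than $3R$, then the marginal of $\mu_t^{U,x}$ on $\bigcup_iS_i$ is the product of its marginals on the $S_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dynamics in $\{v\}^R$ with plus boundary condition and all-plus start dominates its own equilibrium. So the equilibrium magnetization at $v$ under this boundary condition is at most $\sm_{t_1}+2\P(\cG^c)\le N^{-38}$, by~\eqref{eq:mag}.

Apply~\eqref{eq:DSS} with $h'=\infty$ outside $\{v\}^R$ and $h'=0$ inside, and with $h$ encoding an arbitrary pinning inside. It follows that the law of $\sigma_v$ under $\pi$, given the spins on any set, changes by at most $N^{-38}$ if we forget those outside $\{v\}^R$.

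Now reveal the spins of the initial configuration in $S^R$, respectively in $\bigcup_iS_i^R$, one at a time. This proves both statements at time $0$ for these enlarged sets, with error $CN^{-37}$. Outside an event of probability $N^{-100}$, the spins $X_t(S_i)$ are given by a fixed function of the initial spins and the updates in $S_i^R$. The updates in disjoint sets are independent, so the lemma follows.
\end{proof}

\subsection{The distance to equilibrium: Proof of Lemma~\ref{l:profile}}\label{sec:profile}
Fix $x$, drop it from the notation, and let $U=\bigcup_{B\in\cB}B$. Note that $\mu_t^\Lambda=\P_x(X_t\in\cdot)$.

\subsubsection*{Step 1: the corridors can be started in equilibrium}
We show that $\|\mu_t^\Lambda-\mu_t^U\|_\tv\to0$, using the update supports of~\cite{LS13}. By~\eqref{eq:mag}, we can choose $s=C\kappa\lambda^{-1}\log R\le\frac1{10}t_+$ so that
\[ \sm_s+N^{-100}\le p:=e^{-2}(17R)^{-d}\,.\]
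Expose the updates in $(t-s,t]$. Call a site $v$ \emph{bad} if the dynamics in $\{v\}^R$ with plus start and plus boundary disagrees at $v$, at the end of this interval, with the one with minus start and minus boundary. Each site is bad with probability at most $p$, independently for sites at mutual distance more than $2R$. Let $S$ be the $R$-neighborhood of the set of bad sites. Unless the interval contains a chain of $R$ updates, $X_t$ is a function of the exposed updates and $X_{t-s}(S)$.

Link two bad sites if their distance is at most $6R$, and let $k=\lceil\log N\rceil$. Suppose that a cluster contains a path from $w_0$ to a site at distance more than $8Rk$. Let $w_{j+1}$ be the site of this path that follows its last visit to $\{w_j\}^{2R}$. Then $w_0,\ldots,w_k$ are bad, they are at mutual distance more than $2R$, and consecutive ones are within distance $8R$. Such a sequence exists with probability at most $N(17R)^{dk}p^k\le1/N$.

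So, with probability $1-O(1/N)$, the set $S$ is a union of sets $S_i$ at mutual distance more than $4R$, with $|S_i^{2R}|\le R^{3d}$. Since the exposed updates are independent of $X_{t-s}$, it suffices to compare $\mu_{t-s}^\Lambda$ and $\mu_{t-s}^U$ on each such $S$.

For $U'\in\{\Lambda,U\}$, Lemma~\ref{l:local} shows that the marginal of $\mu^{U'}_{t-s}$ on $S$ is within $2N^{-29}$ of
\[ \bigotimes_i\mu_{t-s}^{U'\cap S_i^{2R}}\big|_{S_i}\,.\]
The $i$-th factors of the two products coincide unless $S_i^{2R}$ meets $\Lambda\setminus U$. The sets $S_i^{2R}$ are disjoint, so this happens for at most $6dRN/\ell$ indices. By~\eqref{eq:L4}, each factor is at squared $L^2$-distance at most $R^{C\kappa}e^{-2\lambda t}$ from $\pi|_{S_i}$, where $C$ does not depend on $C_0$. The sum of these squared distances over the indices in question is at most $6dR^{1+C\kappa+5d}/\ell$, which tends to $0$ once $C_0$ is large. Over these indices, both products are therefore within $o(1)$ of $\bigotimes_i\pi|_{S_i}$. This completes Step 1.

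\subsubsection*{Step 2: reduction to a product}
Condition on the times and sites of the updates in $[0,t]$. An update at $v$ replaces a density $f$ by $\Pi_vf$. This leaves $f$ unchanged if $f$ does not depend on $\sigma_v$, and otherwise adds at most the neighbors of $v$ to the set of spins on which $f$ depends. Hence, on $\cG$, the conditional density started from $f_0^{U'}$ depends only on the spins in $(U')^R$. For every set $U'$, it follows that
\begin{equation}\label{eq:suff}
\big\|f_t^{U'}-\pi(f_t^{U'}\mid\sigma_{(U')^R})\big\|_1\le2N^{-100}\,.
\end{equation}
Thus, up to $o(1)$, the distance $\|\mu_t^U-\pi\|_\tv$ is the distance between the marginals on $U^R$. By Lemma~\ref{l:local}, these marginals are within $o(1)$ of $\bigotimes_B\mu_t^B|_{B^R}$ and $\bigotimes_B\pi|_{B^R}$. Combining this with Step 1,
\[ \|\mu_t^\Lambda-\pi\|_\tv=\E\Big(1-\prod_B(1+\xi_B)\Big)^++o(1)\,,\]
where the $\xi_B$ are independent, and $\xi_B$ has the law of $\pi(f_t^B\mid\sigma_{B^R})-1$ under $\pi$.

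\subsubsection*{Step 3: the central limit theorem}
By~\eqref{eq:L4}, we have $\|f_t^B-1\|_4\le N^{-2/5}$. Hence $\sum_B\E|\xi_B|^3\to0$. Interpolating between this $L^4$ bound and~\eqref{eq:suff} shows that $\sum_B\E\xi_B^2=V_x(t)+o(1)$.

Pass to a subsequence along which $V_x(t)\to v\in[0,\infty]$. If $v<\infty$, then Lyapunov's theorem and a Taylor expansion show that $\sum_B\log(1+\xi_B)$ converges in law to $Z\sim\mathcal N(-v/2,v)$. The distance then tends to $\E(1-e^Z)^+=\erf(\sqrt{v/8})$. If $v=\infty$, then
\[ \E\prod_B\sqrt{1+\xi_B}\le\exp\big(-V_x(t)/8+o(1)\big)\to0\,,\]
and the distance tends to $1$. Since $x$ and $t$ were allowed to depend on $n$, the convergence is uniform. \qed

\section{The log-Sobolev inequality near criticality}\label{sec:lsi}

Here $d\ge7$ and $\delta\ge1/n$. We use the following known facts, where $G^\infty$ is the two-point function on $\Z^d$.
\begin{itemize}
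\item $\sum_xG^\infty_{0x}\le C/\delta$ (Aizenman~\cite{Aiz}).
\item $0\le\widehat{G^\infty}(p)\le C/(\beta|p|^2)$ on $[-\pi,\pi]^d$ (the infrared bound~\cite{FSS}).
\item $G_{0x}\le\sum_{u\in\Z^d}G^\infty_{0,x+nu}$, and the torus satisfies $\chi_{\beta_c}\ge cn^{d/2}$ (Liu, Panis and Slade~\cite{LPS}).
\item $\partial_\beta\chi_\beta\le2d\chi_\beta^2$ on the torus (a consequence of the Lebowitz inequality~\cite{Leb}).
\end{itemize}
The last two give $1/\chi\le Cn^{-d/2}+2d\delta$. The first two give $\widehat{G^\infty}(p)\le C/(\delta+|p|^2)$. So, for matrix powers of $G$,
\[ (G^k)_{00}\le\frac CN\sum_p(\delta+|p|^2)^{-k}\qquad(k=3,4)\,,\]
where $p$ ranges over the dual torus. Since $|p|^{-20/3}$ is integrable near $0$ when $d\ge7$, we obtain
\begin{equation}\label{eq:diag}
\chi\asymp\delta^{-1}\,,\qquad(G^3)_{00}\le C\,,\qquad(G^4)_{00}\le C\delta^{-2/3}\,.
\end{equation}

\subsection{Tree bounds in an arbitrary field}
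Let $g$ be a symmetric matrix on $\Lambda$ with $g\ge I$ entrywise. Consider the trees with $k$ labelled leaves in which every internal vertex has degree $3$. Place the leaves at $x_1,\ldots,x_k$, multiply the entries of $g$ along the edges, and sum over the positions of the internal vertices and over the trees. Denote the result by $\cT_k^g(x_1,\ldots,x_k)$; thus $\cT_2^g=g$. Contracting an edge amounts to keeping only diagonal terms, so $\cT_k^g$ also dominates any tree obtained by contractions.

\begin{lemma}\label{l:tree}
Let $Z(h)$ be the partition function of $\pi_{\beta,h}$. For $2\le k\le5$ and all $h\in\R^\Lambda$,
\[ |\partial_{x_1}\cdots\partial_{x_k}\log Z(h)|\le C\,\cT_k^G(x_1,\ldots,x_k)\,.\]
\end{lemma}
\begin{proof}
For the model on an induced subgraph $\Gamma$ with field $h$, define $r_x=r_x^{\Gamma,h}$ by $\langle\sigma_x\rangle=\tanh r_x$. By~\eqref{eq:DSS} with $h'=\infty$ at $x$ only, and by Griffiths' inequality, for $v\ne x$,
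\begin{equation}\label{eq:first}
0\le\partial_vr_x=\tfrac12\big(\langle\sigma_v\mid\sigma_x=1\rangle-\langle\sigma_v\mid\sigma_x=-1\rangle\big)\le G_{xv}\,.
\end{equation}
Also $\partial_xr_x=1=G_{xx}$.

Let $z_1,z_2,\ldots$ be the neighbors of $x$ in $\Gamma$. Flip the fields that $\sigma_x$ exerts on them, one at a time. This gives Weitz's recursion~\cite{Weitz}:
\[ r_x^{\Gamma,h}=h_x+\sum_i\vartheta\big(r_{z_i}^{\Gamma-x,\,h^{(i)}}\big)\,,\qquad\vartheta(r)=\frac12\log\frac{\cosh(r+\beta)}{\cosh(r-\beta)}\,,\]
where $h^{(i)}=h+\beta\sum_{j<i}1_{z_j}-\beta\sum_{j>i}1_{z_j}$. Since
\[ \vartheta'(r)=\frac{\sinh2\beta}{2\cosh(r+\beta)\cosh(r-\beta)}\,,\]
we have $|\vartheta^{(j)}|\le C\vartheta'$ for $j\le4$.

Iterating the recursion assigns to each self-avoiding path $\gamma$ from $x$ a quantity $r_\gamma$. It has the form $r_v^{\Gamma',h'}$, where $v$ is the endpoint of $\gamma$, and $h'-h$ does not depend on $h$. Let $p(\gamma)$ be the product of $\vartheta'(r_{\gamma'})$ over the initial segments $\gamma'$ of $\gamma$ of positive length, including $\gamma$ itself. Differentiating the recursion once gives $\sum_{\gamma:x\to v}p(\gamma)=\partial_vr_x\le G_{xv}$.

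Now let $I$ be a list of two to four sites. Apply $\partial_I$ to the recursion, and iterate on the terms that contain the full derivative $\partial_I$. This yields
\[ |\partial_Ir_x|\le C\sum_\gamma p(\gamma)\sum_{\mathcal P}\prod_{J\in\mathcal P}|\partial_Jr_\gamma|\le C\sum_vG_{xv}\sum_{\mathcal P}\prod_{J\in\mathcal P}\sup_{\Gamma',h'}|\partial_Jr_v^{\Gamma',h'}|\,,\]
where $\mathcal P$ ranges over the partitions of $I$ into at least two parts. By induction from~\eqref{eq:first}, we get $|\partial_Ir_x|\le C\cT^G_{|I|+1}(x,I)$, uniformly in $\Gamma$ and $h$. Finally, $\partial_x\log Z=\tanh r_x$, and $\tanh$ has bounded derivatives, so the chain rule gives the lemma.
\end{proof}

\subsection{Observing the edges}
Fix $h$ and $\beta>0$; for $\beta=0$ the measure is a product and the entropy inequality is standard. For an edge $e=uv$, let $s_e=\sigma_u+\sigma_v$. For $0\le t\le\beta$ and a vector $y$ indexed by the edges, define
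\[ F(t,y)=\log\sum_\sigma\exp\Big(\frac{\beta-t}2|s|^2+h\cdot\sigma+y\cdot s\Big)\,,\qquad K=\nabla^2F\,.\]
All gradients below are in $y$. The corresponding probability measure $\pi^{t,y}$ is an Ising measure at inverse-temperature $\beta-t$, and $K$ is the covariance of $s$ under it. Since $e^F$ solves the backward heat equation,
\begin{equation}\label{eq:HJ}
\partial_tF+\tfrac12\Delta F+\tfrac12|\nabla F|^2=0\,.
\end{equation}

Let $\mathsf A$ be the adjacency matrix, and put $g=(I+\mathsf A)G(I+\mathsf A)$, with $G$ taken at inverse-temperature $\beta-t$. This matrix is translation invariant and positive semi-definite, so $(g^k)_{uv}\le(g^k)_{00}$. By~\eqref{eq:diag},
\begin{equation}\label{eq:g}
\|g\|\le C(\delta+t)^{-1}\,,\qquad(g^3)_{00}\le C\,,\qquad(g^4)_{00}\le Ct^{-2/3}\,.
\end{equation}
Identify each edge with one of its endpoints, so that each site represents $d$ edges. Then Lemma~\ref{l:tree} gives, for $2\le k\le5$,
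\begin{equation}\label{eq:treeF}
|\partial_{e_1}\cdots\partial_{e_k}F|\le C\,\cT_k(e_1,\ldots,e_k)\,,\qquad\text{where }\cT_k=\cT_k^g\,.
\end{equation}
A vector $a$ as an argument of $\cT_k$ means that this argument is summed against $|a_e|$.

\begin{lemma}\label{l:diagrams}
For every unit vector $a$,
\begin{align}
\sum_{e,e'}\cT_3(a,e,e')^2&\le Ct^{-8/3}\,,\label{eq:D1}\\
\sum_{e,e'}(g^2)_{ee'}\,\cT_4(a,a,e,e')&\le Ct^{-11/3}\,,\label{eq:D2}\\
\sum_{e,e',e''}\cT_3(e,e',e'')\,\cT_5(a,a,e,e',e'')&\le Ct^{-11/3}\,.\label{eq:D3}
\end{align}
\end{lemma}
\begin{proof}
Let $b_v=\sum_eg_{ve}|a_e|$, so that $|b|\le C\|g\|$. Let $q=g^2$, and note that $\sum_vq_{0v}^2=(g^4)_{00}$. Up to constant factors, the sum in~\eqref{eq:D1} is
\[ \sum_{u,v}b_ub_vq_{uv}^2\le|b|^2(g^4)_{00}\,,\]
and the sum in~\eqref{eq:D2} is
\[ \sum_{u,v}g_{uv}\big(b_u^2(g^4)_{vv}+2b_ub_v(g^4)_{uv}\big)\le3\|g\|\,|b|^2(g^4)_{00}\,.\]

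In~\eqref{eq:D3}, the internal vertices of a five-leaf tree form a path $u,v,w$. Let $z$ be the internal vertex of the three-leaf tree. The two leaves $a$ are attached at the same end of the path, at one end and the middle, or at opposite ends. These cases give the sums over $u,v,w,z$ of
\[ b_u^2\,g_{uv}g_{vw}\,q_{vz}q_{wz}^2\,,\qquad b_ub_v\,g_{uv}g_{vw}\,q_{uz}q_{wz}^2\,,\qquad b_ub_w\,g_{uv}g_{vw}\,q_{uz}q_{vz}q_{wz}\,.\]
In the first two cases, fix $u,v$ and $z-w$. The sum over $w$ then produces an entry of $g^3$, and the sum over $z-w$ produces $(g^4)_{00}$. So both sums are at most $\|g\|\,|b|^2(g^3)_{00}(g^4)_{00}$. The third case reduces to the first, because $2b_ub_wq_{uz}q_{wz}\le b_u^2q_{wz}^2+b_w^2q_{uz}^2$. Now use~\eqref{eq:g}.
\end{proof}

We will use the standard Gaussian interpolation formula. If $Y$ is Gaussian with covariance $wI$, and $Y^r$ is a copy of $Y$ with correlation $r$, then
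\begin{equation}\label{eq:gauss}
\Cov\big(f_1(Y),f_2(Y^r)\big)=w\int_0^r\E\big[\nabla f_1(Y)\cdot\nabla f_2(Y^{r'})\big]\,dr'\,.
\end{equation}

\subsection{The averaged covariance}
The coefficient $1$ of $T^{-1}$ in the next lemma is what produces the sharp exponent.

\begin{lemma}\label{l:riccati}
Let $Z$ be a standard Gaussian vector. For all $0<T\le\beta$ and all $y$,
\[ \E K(T,y+\sqrt T\,Z)\preceq\big(T^{-1}+CT^{-5/6}\big)I\,.\]
\end{lemma}
\begin{proof}
Put $\epsilon=T^{1/6}\le0.9$ and $t_0=\epsilon T$. For $t_0\le t\le T$, let $w(t)=(t-t_0)/(1-\epsilon)$. Then $w(T)=T$, $w(t)\le t$ and $w'\ge1+\epsilon$. Let $Y=y+\sqrt{w(t)}\,Z$, and let a bar denote the expectation of a function at $(t,Y)$.

Fix a unit vector $a$, and let $\phi=\langle a,Ka\rangle$. Differentiating~\eqref{eq:HJ} twice gives
\[ \partial_t\phi+\tfrac12\Delta\phi=-|Ka|^2-\nabla F\cdot\nabla\phi\,.\]
Since $\E|Ka|^2\ge\bar\phi^{\,2}$, it follows that
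\[ \partial_t\bar\phi\le\frac{w'-1}2\Delta\bar\phi-\bar\phi^{\,2}-\nabla\bar F\cdot\nabla\bar\phi-\sum_e\Cov(\partial_eF,\partial_e\phi)\,.\]
By~\eqref{eq:gauss}, the last sum equals $w\int_0^1\sum_{e,e'}\E[K_{ee'}(Y)\,\partial_e\partial_{e'}\phi(Y^r)]\,dr$. Apply~\eqref{eq:gauss} once more, followed by~\eqref{eq:treeF} and~\eqref{eq:D3}. This gives
\[ \Big|\sum_e\Cov(\partial_eF,\partial_e\phi)-w\tr(\bar K\nabla^2\bar\phi)\Big|\le Cw^2t^{-11/3}\,.\]
The second-order terms therefore have the coefficient matrix $\frac{w'-1}2I-w\bar K$. We complete it to
\[ \mathcal A=\frac{w'-1}2I-w\bar K+\frac{w^2}{2\epsilon}\bar K^2\succeq\frac1{2\epsilon}(\epsilon I-w\bar K)^2\succeq0\,.\]
By~\eqref{eq:treeF} and~\eqref{eq:D2}, the cost of doing so is $\frac{w^2}{2\epsilon}|\tr(\bar K^2\nabla^2\bar\phi)|\le C\epsilon^{-1}w^2t^{-11/3}$. The two errors together are at most $C\epsilon^{-1}t^{-5/3}\le C\epsilon\,(t-t_0)^{-2}$. So, with $\alpha=C\epsilon$,
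\[ \partial_t\bar\phi\le\tr(\mathcal A\nabla^2\bar\phi)-\nabla\bar F\cdot\nabla\bar\phi-\bar\phi^{\,2}+\frac\alpha{(t-t_0)^2}\,.\]

For fixed $n$ and $T$, the functions $\bar\phi$, $\mathcal A$ and $\nabla\bar F$ are bounded. For $\gamma>0$, consider
\[ \psi(t,y)=\frac{1+\alpha}{t-t_0}+\gamma e^{Lt}\sqrt{1+|y|^2}\,.\]
It exceeds $\bar\phi$ near $t=t_0$ and for large $|y|$. Suppose that the two functions meet, and consider the first time at which they do. There $\partial_t\bar\phi\ge\partial_t\psi$, $\nabla\bar\phi=\nabla\psi$ and $\nabla^2\bar\phi\preceq\nabla^2\psi$. Since $(1+\alpha)^2-\alpha\ge1+\alpha$, this contradicts the differential inequality once $L$ is large in terms of the bounds on $\mathcal A$ and $\nabla\bar F$. Letting $\gamma\to0$, we obtain $\bar\phi(T,y)\le(1+C\epsilon)/((1-\epsilon)T)$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lsi}}
Normalize $f$ so that $\pi_{\beta,h}(f)=1$. Sample $\sigma$ from $f\pi_{\beta,h}$, and let $Y_t=ts(\sigma)+W_t$, where $W$ is an independent Brownian motion. Given $Y$ up to time $t$, the law of $\sigma$ is proportional to $f\pi^{t,Y_t}$. Put
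\[ \Phi(t,y)=\log\pi^{t,y}(f)\,,\qquad u=\nabla\Phi\,.\]
Then $Y$ is a diffusion with drift $\nabla F+u$, the conditional mean of $s$. Let $\cD=\partial_t+\frac12\Delta+(\nabla F+u)\cdot\nabla$. Both $F$ and $F+\Phi$ solve~\eqref{eq:HJ}, so $\cD\Phi=\frac12|u|^2$ and $\cD u=-Ku$. Write $e(t)=\E|u(t,Y_t)|^2$. It\^o's formula gives
\begin{equation}\label{eq:ito}
\Ent f=J+\frac12\int_0^\beta e(t)\,dt\,,\qquad e'(t)=\E\|\nabla u\|_\hs^2-2\E\langle u,Ku\rangle\,.
\end{equation}
Here $J$ is the expected relative entropy of the conditional law of $\sigma$ at time $\beta$ with respect to $\pi^{\beta,Y_\beta}$.

The measure $\pi^{\beta,y}$ is a product. So superadditivity of relative entropy and Pinsker's inequality give $e(\beta)\le8dJ$. Moreover, $J$ is the expectation of $\Ent(f\mid Y_\beta)$ when $\sigma$ is sampled from $\pi_{\beta,h}$ instead. Tensorize this entropy, and then drop the conditioning on $Y_\beta$, which can only increase each term by Jensen's inequality. This gives
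\begin{equation}\label{eq:J}
J\le\sum_v\pi_{\beta,h}(\Ent_vf)\,.
\end{equation}

It remains to bound $e(t)$ in terms of $e(\beta)$. Condition on $\sigma$, so that $Y_t$ is Gaussian with covariance $tI$. Under this conditioning,
\[ \E\langle u,Ku\rangle=\E\langle u,(\E K)u\rangle+\sum_{e,e'}\Cov(K_{ee'},u_eu_{e'})\,.\]
Lemma~\ref{l:riccati} bounds the first term. By~\eqref{eq:gauss}, \eqref{eq:treeF} and~\eqref{eq:D1}, the second is at most
\[ Ct\,\E\sum_{e,e''}\cT_3(u,e,e'')\,|\partial_{e''}u_e|\le Ct^{-1/3}\,\E\big[|u|\,\|\nabla u\|_\hs\big]\le\tfrac12\E\|\nabla u\|_\hs^2+Ct^{-2/3}\E|u|^2\,.\]
Averaging over $\sigma$ and using~\eqref{eq:ito}, we find that
\[ e'(t)\ge-2\big(t^{-1}+Ct^{-5/6}\big)e(t)\,.\]
We also have $e'(t)\ge-C\delta^{-1}e(t)$, since $\|K\|\le C\|g\|$. Use the first bound for $t\ge\delta$ and the second for $t\le\delta$. As $t^{-5/6}$ is integrable, this gives $e(t)\le C(t+\delta)^{-2}e(\beta)$ for all $t\in[0,\beta]$. Hence $\Ent f\le C\delta^{-1}J$, and~\eqref{eq:J} proves the entropy inequality.

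At zero field, the conditional probabilities of a spin are bounded away from $0$, so $\Ent_v(f^2)\le C\var_vf$. Thus $\tau\le C/\delta$. The remaining estimates follow from~\eqref{eq:order} and~\eqref{eq:diag}. \qed

\section{Slow monotone perturbations}\label{sec:linear}

In this section $d\ge7$, $\delta\ge1/n$ and $\sigma\sim\pi$. We now observe the sites: $Y_t=t\sigma+W_t$, where $W$ is a Brownian motion in $\R^\Lambda$. Given $Y_t=y$, the law of $\sigma$ is $\pi_{\beta,y}$.

\subsection{Two inequalities}

\begin{lemma}\label{l:resid}
For all $T>0$ and all $\rho$, we have $\E\var(\rho\mid Y_T)\le C\,\cE(\rho)/T$.
\end{lemma}
\begin{proof}
Observing $Y_T$ is equivalent to observing two conditionally independent copies $Y',Y''$ of $Y_{T/2}$. Let $t=\min\{T/8d,\beta\}$. The linear map $\sigma\mapsto s$ has squared norm at most $4d$. So, by adding independent noise to a linear image of $Y'$, we can produce an edge observation $\tilde Y$ with mean $ts$ and covariance $tI$.

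Given $\tilde Y$ and $Y''$, the law of $\sigma$ is an Ising measure at inverse-temperature $\beta-t$. Linearizing Theorem~\ref{thm:lsi} gives a Poincar\'e inequality for this measure. Since discarding information increases expected conditional variances,
\[ \E\var(\rho\mid Y_T)\le\E\var(\rho\mid\tilde Y,Y'')\le\frac C{\delta+t}\sum_v\E\var(\rho\mid\sigma_{\Lambda\setminus v},Y'')\,.\]
The sign of $Y''_v$ differs from $\sigma_v$ with probability at most $e^{-T/4}$. So the $v$-th term is at most $Ce^{-T/4}\pi(\var_v\rho)$. Finally, $e^{-T/4}/(\delta+t)\le C/T$, whether $t=T/8d$ or $t=\beta$.
\end{proof}

The next lemma is an analogue, for strongly log-concave measures, of the directed Poincar\'e inequality of~\cite{FP}. Negative parts of vectors are taken coordinatewise.

\begin{lemma}\label{l:directed}
Let $\nu=e^{-Q}dy$ be a probability measure on $\R^N$, with $Q$ smooth and $\nabla^2Q\succeq kI$ for some $k>0$. For every $\Phi\in H^1(\nu)$ there is a coordinatewise increasing function $H$ such that, in $L^2(\nu)$,
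\[ \|\Phi-H\|^2\le k^{-1}\|(\nabla\Phi)^-\|^2\,.\]
\end{lemma}
\begin{proof}
Let $q(r)=\frac\epsilon2r^2+\frac1{2\epsilon}(r^-)^2$. Let $H_\epsilon$ minimize $\frac12\|H-\Phi\|^2+\sum_i\int q(\partial_iH)\,d\nu$ over $H^1(\nu)$, and put $\omega_i=q'(\partial_iH_\epsilon)$. The Euler--Lagrange equation reads
\[ H_\epsilon-\Phi=\dv_\nu\omega:=\dv\omega-\nabla Q\cdot\omega\,.\]
Since $q'$ is increasing and bi-Lipschitz, the method of difference quotients gives $H_\epsilon\in H^2_{\mathrm{loc}}$. Almost everywhere,
\[ \sum_{i,j}\partial_j\omega_i\,\partial_i\omega_j=\sum_{i,j}q''(\partial_iH_\epsilon)\,q''(\partial_jH_\epsilon)\,(\partial_i\partial_jH_\epsilon)^2\ge0\,.\]
For a compactly supported vector field $\xi\in H^1$, integration by parts gives
\[ \|\dv_\nu\xi\|^2=\int\Big(\sum_{i,j}\partial_j\xi_i\,\partial_i\xi_j+\langle\xi,\nabla^2Q\,\xi\rangle\Big)d\nu\,.\]
Take $\xi=\zeta\omega$, where $\zeta\uparrow1$ are smooth cutoffs whose first two derivatives tend to $0$ uniformly. After one more integration by parts, the terms on the right that contain derivatives of $\zeta$ add up to
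\[ \int\Big((\omega\cdot\nabla\zeta)^2-(\omega\cdot\nabla\zeta^2)\dv_\nu\omega-\langle\omega,\nabla^2(\zeta^2)\,\omega\rangle\Big)d\nu\,,\]
which tends to $0$. Therefore $\|H_\epsilon-\Phi\|^2\ge k\|\omega\|^2$.

Now test the Euler--Lagrange equation against $H_\epsilon-\Phi$. We have
\[ \omega\cdot\nabla H_\epsilon=\epsilon|\nabla H_\epsilon|^2+\epsilon^{-1}|(\nabla H_\epsilon)^-|^2\,,\qquad\omega\cdot\nabla\Phi\le\epsilon|\nabla H_\epsilon||\nabla\Phi|+|\omega||(\nabla\Phi)^-|\,.\]
It follows that
\[ \|H_\epsilon-\Phi\|^2+\epsilon^{-1}\|(\nabla H_\epsilon)^-\|^2\le k^{-1/2}\|H_\epsilon-\Phi\|\,\|(\nabla\Phi)^-\|+\tfrac\epsilon4\|\nabla\Phi\|^2\,.\]
Any weak $L^2(\nu)$ limit point of $H_\epsilon$ as $\epsilon\to0$ has non-negative distributional derivatives and satisfies the stated bound.
\end{proof}

\subsection{The projection on linear functions: Proof of Lemma~\ref{l:linear}}
The hypothesis implies that $\pi(\rho)=0$. We may assume that $\|\rho\|_2=1$ and $\cE(\rho)\le A/\chi$, and we must show that $\sum_x\langle\rho,\sigma_x\rangle^2\ge c_A\chi$. Put
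\[ \Psi(y)=\pi_{\beta,y}(\rho)\,,\qquad u=\nabla\Psi\,,\qquad a(t)=\E\Psi(Y_t)^2\le1\,.\]
Let $K(y)$ be the covariance matrix of $\pi_{\beta,y}$, so that $0\preceq K\preceq\chi I$ by~\eqref{eq:DSS}. The process $Y$ is a diffusion with drift $\pi_{\beta,y}(\sigma)$. Its generator annihilates $\Psi$, since $\Psi(Y_t)$ is a martingale, and hence maps $u$ to $-Ku$. Therefore
\begin{equation}\label{eq:a}
a'=\E|u|^2\,,\qquad a''=\E\|\nabla u\|_\hs^2-2\E\langle u,Ku\rangle\,.
\end{equation}
The law $\nu_t$ of $Y_t$ has a density $e^{-Q}$ with $\nabla^2Q=t^{-1}I-K$.

\subsubsection*{Step 1: a weak observation already detects $\rho$}
Let $\mathcal L=\Delta-\nabla Q\cdot\nabla$. The Cauchy--Schwarz inequality and Bochner's formula give
\[ \frac{(a')^2}a\le\E(\mathcal L\Psi)^2=\E\|\nabla u\|_\hs^2+\E\langle u,(t^{-1}I-K)u\rangle\le a''+\frac{a'}t+\chi a'\,.\]
So the quotient $\mathcal N(t)=ta'(t)/a(t)$ satisfies $(\log\mathcal N)'\ge-\chi$.

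By Lemma~\ref{l:resid}, $a(T_1)\ge\frac12$ for $T_1=CA/\chi\ge1/\chi$. Hence some $T\in[T_1,2T_1]$ has $a'(T)\le1/(2T_1)$, and thus $\mathcal N(T)\le2$. It follows that $\mathcal N\le C_A$ on $(0,T]$. Integrating this bound, on the interval $[\frac1{4\chi},\frac1{2\chi}]$ we have
\begin{equation}\label{eq:a2}
a(t)\ge c_A\,,\qquad a'(t)\le C_A\chi\,.
\end{equation}
By~\eqref{eq:a}, the integral of $\E\|\nabla u\|_\hs^2$ over this interval is at most $a'(\frac1{2\chi})+2\chi\le C_A\chi$. Fix $t$ in the interval with $\E\|\nabla u\|_\hs^2\le C_A\chi^2$. At this time $\nabla^2Q\succeq\chi I$. From now on, norms of functions of $y$ are those of $L^2(\nu_t)$.

\subsubsection*{Step 2: a linear function minus $\Psi$ is almost increasing}
By the Bakry--\'Emery criterion~\cite{BGL}, $\Ent_{\nu_t}(u_x^2)\le\frac2\chi\|\nabla u_x\|^2$. Let $L>1$ and $b_x=L\|u_x\|$. On the event $u_x>b_x$ we have $\log(u_x^2/\|u_x\|^2)>2\log L$, and $r\log r\ge-1$ for all $r\ge0$. Therefore
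\[ \sum_x\|(u_x-b_x)^+\|^2\le\sum_x\frac{\Ent_{\nu_t}(u_x^2)+\|u_x\|^2}{2\log L}\le\frac{C_A\chi}{\log L}\,.\]
Apply Lemma~\ref{l:directed} to $\Phi(y)=b\cdot y-\Psi(y)$ with $k=\chi$. It gives an increasing function $H$ with $\|\Phi-H\|^2\le C_A/\log L$.

\subsubsection*{Step 3: using monotonicity}
The function $\sigma\mapsto\E[H(Y_t)\mid\sigma]$ is increasing. So the hypothesis on $\rho$ gives
\[ 0\le\E[\rho(\sigma)H(Y_t)]=\E[\Psi(Y_t)H(Y_t)]\le t\sum_xb_x\langle\rho,\sigma_x\rangle-a(t)+\sqrt{C_A/\log L}\,.\]
Choose $L$, depending only on $A$ and $d$, so that the last term is at most $c_A/2$, with $c_A$ as in~\eqref{eq:a2}. Since $t\le1/\chi$ and $|b|^2=L^2a'(t)\le L^2C_A\chi$, the Cauchy--Schwarz inequality yields
\[ \sum_x\langle\rho,\sigma_x\rangle^2\ge\frac{c_A^2}{4L^2C_A}\,\chi\,,\]
as required. \qed

\end{document}
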